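# Pass-Efficient Algorithms for Random Walks in Directed Graph Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

Random walks are a basic tool for ranking, clustering and exploring large graphs. If the edges do not fit into memory, a walk has to be generated from a few sequential passes over the edge list.

For a walk of length $L$ in a graph with $n$ vertices, existing algorithms with $\tilde O(n)$ space make about $\sqrt L$ passes, while those with one or two passes use space about $n\sqrt L$ or more. Panigrahy asked in 2009 whether $\tilde O(n)$ space and polylogarithmically many passes can be achieved together.

We give an algorithm that samples an exactly distributed walk in any directed graph and, with high probability, uses $O(\log^4 n)$ passes and $\tilde O(n+L)$ space. This answers the question positively for all $L=\tilde O(n)$. The algorithm first samples a coarse version of the walk that rarely revisits a vertex, and then resolves the omitted segments in bulk. For longer walks with $L\le n^2$, we show that $\tilde\Theta(L/n)$ passes are necessary and sufficient to write out the walk in $\tilde O(n)$ space.

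## 1 Introduction

Many methods for analyzing networks are built on random walks, including PageRank and local clustering. The networks of interest often have far more edges than vertices, so that the vertices fit into memory while the edges can only be scanned. This situation is captured by the *semi-streaming model*, which allows $n\operatorname{polylog} n$ bits of memory and counts passes over the edges.

Random walks are difficult in this model, since each step determines which edges are needed next. A direct simulation spends one pass per step. We study how far this can be reduced for the following problem.

**Definition 1 (Random walk problem).** The input is a directed graph on a set $V$ of $n$ vertices, whose $m$ edges are streamed in arbitrary order. Loops and parallel edges are allowed, and each vertex $u$ has out-degree $d(u)\ge1$. Given a start vertex $u_0$ and a length $L$, the task is to output $(u_0,\dots,u_L)$, where $u_{t+1}$ is the head of a uniformly random edge leaving $u_t$. We assume $m,L\le n^{O(1)}$.

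### Related Work

Das Sarma, Gollapudi and Panigrahy [8] stitch together short precomputed walks and obtain $O(\sqrt L)$ passes in $\tilde O(n)$ space. Panigrahy [17] then asked whether polylogarithmically many passes suffice in the same space.

Later work settled the cases of one and two passes. Jin [10] showed that the space complexity of one pass is $\tilde\Theta(nL)$ for directed and $\tilde\Theta(n\sqrt L)$ for undirected graphs, for $L\le n$. Chen et al. [5] showed that it is $\tilde\Theta(n\sqrt L)$ for two passes in directed graphs. Their algorithm classifies vertices by return probability, as ours does. They also proved a lower bound of $\tilde\Omega(nL^{1/p})$ for every constant number $p$ of passes. We are not aware of an earlier polynomial improvement over $\sqrt L$ passes in $\tilde O(n)$ space, even for undirected graphs.

Kelner and Mądry [12] and Schild [18] accelerate undirected walks by jumping to the exit of a region, using a linear system to compute the exit distribution. Their goal is a random spanning tree, so the skipped steps are never recovered. Łącki et al. [14] generate walks in the massively parallel model by supplying each vertex with samples in proportion to its expected number of visits. We use both ideas, and credit further tools where they appear.

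### Our contribution

Our main result is the algorithm StreamWalk (Section 4). It samples $k$ independent walks of length $L$ from exactly the correct distribution. With high probability, it uses $O(\log^4 n)$ passes and $\tilde O(n+kL)$ bits. For one walk of length $n$, the number of passes in the semi-streaming model thus drops from about $\sqrt n$ to $O(\log^4 n)$.

The starting point is the two-phase sampling that Allendorf, Meyer, Penschuck and Tran [2] use for preferential attachment in external memory. Their generator first samples only the degree of each host, which suffices to continue the process, and records a request. It later serves the requests grouped by degree instead of by time. We sample only the vertex at which the walk leaves a region, and record a request for the path inside the region. These requests are later served grouped by their level in a hierarchy of regions (Section 3).

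The main new ingredient is the hierarchy itself. We show that every directed graph admits $O(\log^2 n)$ levels of regions, of total size $\tilde O(n)$, such that every walk we actually simulate visits each state at most twice in expectation. Such walks are easy to sample from a stream (Section 2).

In Section 6, we prove that writing out a walk of length $L\le n^2$ with $M$ bits of memory requires $\Omega(L/M)$ passes. Hence the pass complexity is $\tilde\Theta(1+L/M)$ for all $M\ge n\log^{c_0}n$, where $c_0$ is a constant. We also show that computing a single $L$-step transition probability to additive error $n^{-3}$ requires $\tilde\Omega(n)$ passes in $\tilde O(n)$ space.

### Preliminaries and notation

We charge for passes and for bits of memory, but not for computation. The notation $\tilde O$ hides factors $\operatorname{polylog} n$, and *polynomial* means $n^{O(1)}$. An event holds *with high probability* (whp) if it fails with probability at most $n^{-c}$, where the constant $c$ can be chosen freely. Coins of rational bias are flipped exactly, by comparison with a lazily generated uniform number. All vectors are row vectors.

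A *chain* is a non-negative square matrix $Q$ with row sums at most $1$. The mass missing from row $u$ is the probability $Q(u,\dagger)$ of moving to an absorbing state $\dagger$. We require that $\dagger$ is reached almost surely. A *$Q$-walk* is a complete trajectory, ending in $\dagger$.

For a set $U$ of states, let $Q_U$ be the principal submatrix on $U$, and let $G_U=(I-Q_U)^{-1}$. The entry $G_U(v,u)$ is the expected number of visits to $u$ before a walk from $v$ leaves $U$. Let $r_U(u)$ be the probability that a walk from $u$ returns to $u$ without leaving $U$. Then
$$G_U(v,u)\le G_U(u,u)=\frac1{1-r_U(u)}.$$
We call $U$ *light* if $r_U(u)\le1/2$ for all $u\in U$. A chain is light if its whole state set is light.

A chain on $\tilde O(n)$ states is *streamed* if one pass and $\tilde O(n)$ bits suffice to enumerate polynomially many *items* $(u,v,w)$ with $w\ge0$, such that the weights $w$ for each pair $(u,v)$ sum to $Q(u,v)$. This includes $v=\dagger$. The weights of a row must be rationals with a common denominator of $\operatorname{polylog} n$ bits.

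We need the following solver, which adapts the methods of Cohen et al. [6, 7] to streams. It is proved in Section 5.

**Lemma 1.** Let $Q$ be a streamed chain whose walks have polynomially bounded expected length. Let $\beta$ be a stored vector with polynomially bounded entries, and let $\zeta\ge n^{-O(1)}$. With $O(\log^2 n)$ passes and $\tilde O(n)$ bits, we can compute whp a vector $y$ with
$$\|y(I-Q)-\beta\|_\infty\le\zeta .$$
The entries of $y$ are polynomially bounded multiples of $2^{-O(\log n)}$.

## 2 Algorithm for Light Chains

We begin with chains whose walks rarely revisit a state. The general case is later reduced to this one.

### 2.1 Sampling Method

A *list* for a state $u$ is a sequence of independent samples from row $u$ of $Q$. If $Q$ is streamed, one pass draws lists of prescribed lengths for all states, using one weighted reservoir per entry. As in Wilson's algorithm [21], a walk is simulated by letting each departure from $u$ consume the next entry of the list of $u$. Walks that share no entries are independent and exactly distributed.

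The difficulty lies in choosing the lengths. Consider $n^{3/4}$ cliques of size $n^{1/4}$, each with a few edges to other cliques. A walk of length $n$ enters only about $\sqrt n$ cliques, but visits each of their vertices about $n^{1/4}$ times. We do not know these cliques in advance, and long lists for all cliques do not fit into memory.

Bounded return probabilities remove this obstacle. We first use them to estimate probabilities. A *$U$-excursion* from $v$ is a walk from $v$, stopped at the first time $t\ge1$ at which it is outside $U$.

**Lemma 2.** Let $Q$ be a streamed chain and let $G_U(u,u)\le6$ for all $u\in U$. Fix polynomially many events, each concerning the $U$-excursion from one state. One pass and $\tilde O(n/\xi^2)$ bits suffice to estimate all their probabilities up to $\pm\xi$ whp.

*Proof.* We draw $K=\Theta(\xi^{-2}\log n)$ independent tables. Each holds a list of length $t=\Theta(\log n)$ for every state. For each start state and each table, we simulate one excursion, reading the lists from their beginning.

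Regard the lists as prefixes of infinite lists. The $K$ excursions from the same state are then exact and independent. By Hoeffding's inequality and a union bound, all empirical frequencies are accurate whp. Since $r_U(u)\le5/6$, an excursion leaves a given state more than $t$ times with probability at most $(5/6)^t$. Hence whp only stored entries are read. Each estimate can be recomputed from the tables when it is needed. ∎

### 2.2 LightWalk

To obtain many independent walks, we size each list by the expected number of visits. Let $G=(I-Q)^{-1}$, and let $c_1$ be a large constant.

**Algorithm 1: LightWalk**

*Data:* a streamed chain $Q$ and polynomially many start states $s_1,\dots,s_k$.

1. Let $\beta(v)=|\{j:s_j=v\}|$. Use Lemma 1 to compute $y$ with $\|y-\beta G\|_\infty\le1$.
2. Draw a list of length $\lceil5(|y(v)|+1)+c_1\log n\rceil$ for each state $v$.
3. Simulate the walks one after another, never reusing an entry. If a list is exhausted, extend it in an additional pass.

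**Lemma 3.** LightWalk always outputs independent $Q$-walks. If $Q$ is light and the walks have expected total length $\Lambda$, then whp it uses $O(\log^2 n)$ passes and $\tilde O(n+\Lambda)$ bits.

*Proof.* Every step uses a fresh sample, which gives the first claim.

Let $Q$ be light with $N$ states. All entries of $G$ are at most $2$, so walks have expected length at most $2N$. Lemma 1 with $\zeta=1/(2N)$ therefore gives the accuracy required in line 1.

Let $\mu=\beta G$ and fix a state $v$. If $Z_j$ counts the visits of walk $j$ to $v$, then $\Pr[Z_j\ge t]\le G(s_j,v)\,2^{-(t-1)}$ for $t\ge1$. Thus
$$\mathbb E\big[(3/2)^{Z_j}\big]=1+\frac12\sum_{t\ge1}(3/2)^{t-1}\Pr[Z_j\ge t]\le1+2G(s_j,v).$$
By independence, $\Pr[\sum_jZ_j\ge t]\le e^{2\mu(v)}(2/3)^t$. Since $5\ln(3/2)>2$, whp no list is exhausted. As $\sum_v\mu(v)=\Lambda$, the lists have total length $O(\Lambda+N\log n)$. ∎

## 3 Two-Phase Algorithm

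In this section, we show how to skip segments of a walk and recover them later. Let $Q$ be a streamed chain on $V$ whose items have powers of two as denominators. We are given a set $S\subseteq V$ of *terminals* and write $W=V\setminus S$. Each terminal $f$ has a *cell* $C_f$ with $f\in C_f\subseteq W\cup\{f\}$. Cells may overlap, but their total size is $\tilde O(n)$.

### 3.1 Shortcuts

We would like to jump from $f$ to the first vertex outside $C_f$. However, Lemma 1 only approximates the distribution of this vertex. To remain exact, we describe the jump by a local stopping rule in the sense of Lovász and Winkler [16].

Let $x_f\ge0$ be a vector supported on $C_f$, and set $x_f(\dagger)=0$. For $b\in V\cup\{\dagger\}$, define
$$z_f(b)=\mathbf 1[b=f]+\sum_a x_f(a)Q(a,b),\qquad q_f(b)=z_f(b)-x_f(b).$$
We call $x_f$ a *shortcut* if $q_f\ge0$. The entries of $q_f$ sum to $1$, so $q_f$ is then a distribution. One may think of $x_f$ and $z_f$ as expected numbers of departures and arrivals.

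A shortcut defines a random *segment*. Start a $Q$-walk at $f$. Whenever the walk is at $b$, including at time $0$, continue with probability $x_f(b)/z_f(b)$ and stop otherwise.

**Lemma 4.** The last vertex of the segment has distribution $q_f$. Given this vertex, the reversed segment is generated by the following *backward process*: at vertex $b$, finish with probability $\mathbf 1[b=f]/z_f(b)$, and move to $a$ with probability $x_f(a)Q(a,b)/z_f(b)$.

*Proof.* We drop the index $f$. The probability of a segment $f=a_0,\dots,a_t$ is
$$\left(\prod_{j<t}\frac{x(a_j)Q(a_j,a_{j+1})}{z(a_j)}\right)\frac{q(a_t)}{z(a_t)}
=q(a_t)\left(\prod_{j<t}\frac{x(a_j)Q(a_j,a_{j+1})}{z(a_{j+1})}\right)\frac1{z(f)} .$$
The right side is $q(a_t)$ times the probability that the backward process from $a_t$ produces this path. Segments are almost surely finite, so summing over all of them gives
$$1=\sum_b q(b)\Pr[\text{the backward process from $b$ finishes}].$$
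Hence the process finishes almost surely whenever $q(b)>0$, and both claims follow. ∎

We call a shortcut *$\delta$-tight* if $q_f(C_f)\le\delta$.

**Lemma 5.** Let $Q(u,\dagger)\ge\alpha'$ for all $u$, where $\alpha',\delta\ge n^{-O(1)}$. With $O(\log^2 n)$ passes and $\tilde O(n)$ bits, we can compute whp $\delta$-tight shortcuts for all terminals, and we can verify the result exactly. Every $\delta$-tight shortcut satisfies $q_f(\dagger)\ge(1-\delta)\alpha'$.

*Proof.* The block-diagonal chain with blocks $Q_{C_f}$ has $\tilde O(n)$ states. It is streamed, since each item of $Q$ can be copied to all cells that contain its tail. Its walks have expected length at most $1/\alpha'$.

Let $\zeta$ be the largest power of two not exceeding $\delta/(2n)$, and let $e_f$ be the unit vector of $f$. We apply Lemma 1 once, with right-hand side $e_f-\zeta\mathbf 1$ in block $f$. This yields vectors $y_f$ such that, entrywise,
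$$0\le e_f-y_f(I-Q_{C_f})\le2\zeta .$$
Set $x_f=\max\{y_f,0\}$. On $C_f$, we have $y_f\le e_f+y_fQ_{C_f}\le z_f$ and $0\le z_f$. So $x_f\le z_f$, and $x_f$ is a shortcut.

Let $o(a)=1-Q(a,C_f)\in[0,1]$. Summing over the cell gives
$$q_f(C_f)=1-\sum_ax_f(a)o(a)\le1-\sum_ay_f(a)o(a)\le2\zeta n\le\delta .$$
One more pass computes $z_f$ exactly on $C_f$, which verifies both properties.

Finally, the first equality in the last display shows that every $\delta$-tight shortcut has $\sum_ax_f(a)\ge1-\delta$. Therefore $q_f(\dagger)=\sum_ax_f(a)Q(a,\dagger)\ge(1-\delta)\alpha'$. ∎

### 3.2 Unfold

Let $Q'$ arise from $Q$ by replacing the row of each terminal $f$ with $q_f$, for shortcuts as in Lemma 5 with $\delta<1$. The first phase samples $Q'$-walks. The second phase, Unfold, inserts the missing segments.

A segment may visit its terminal very often. We therefore cut the backward process at its visits to $f$ and treat the pieces separately. A *request* $(f,b)$ asks for a path that starts at $b$, first moves to a vertex $a$ with probability proportional to $x_f(a)Q(a,b)$, and then follows the backward process until it is at $f$.

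After their first move, all requests are walks in one chain $R$. Its states are the pairs $(f,b)$ with $b\in C_f\setminus\{f\}$ and $x_f(b)>0$, and
$$R\big((f,b),(f,a)\big)=\frac{x_f(a)Q(a,b)}{z_f(b)},$$
where $(f,f)$ is identified with $\dagger$. Since $x_f$ and $z_f$ are stored on $C_f$, the items of $R$ are obtained directly from those of $Q$. Thus $R$ is streamed.

**Algorithm 2: Unfold**

*Data:* a collection of $Q'$-walks.

1. For each step $f\to b$ with $f\in S$:
   - If $b\ne f$, store a request $(f,b)$.
   - Draw the number $g\ge0$ of failures before the first success in trials with success probability $1/z_f(f)$. Store $g$ requests $(f,f)$.
2. In one pass, sample the first move of every request.
3. Complete the requests by one call of LightWalk on $R$.
4. For each step from line 1, concatenate its paths, reverse the result, and substitute it for the step.

**Lemma 6.** Unfold turns independent $Q'$-walks into independent $Q$-walks with the same start vertices. If $W$ is light in $Q$, then $R$ is light.

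*Proof.* Consider a closed walk $(f,b_0),\dots,(f,b_t)$ in $R$, where $b_t=b_0$. Its probability is
$$\prod_{j<t}\frac{x_f(b_j)}{z_f(b_j)}\cdot\prod_{j<t}Q(b_{j+1},b_j).$$
The first product is at most $1$. The second is the probability of the reversed closed walk in $Q_W$. So an $R$-walk from $(f,b)$ visits $(f,b)$ at most $G_W(b,b)$ times in expectation. In particular, $R$ is a chain, and it is light if $W$ is light.

Now generate a trajectory by appending a segment whenever the current vertex is a terminal, and a single step otherwise. Every move follows $Q$, so the trajectory is a $Q$-walk. By Lemma 4, the endpoints of the pieces form a $Q'$-walk. Given this walk, the reversed segments are independent backward processes.

A backward process finishes with probability $1/z_f(f)$ at each visit to $f$, and its pieces between these visits are independent. These pieces are exactly what the requests generate. ∎

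## 4 General Algorithm

We now apply shortcuts repeatedly until the whole chain is light. The analysis relies on the loop measure of a chain (see [15, Chapter 9]). The *mass* of a closed walk $\omega=(u_0,\dots,u_j)$ with $u_j=u_0$ and $j\ge1$ is
$$\nu(\omega)=\frac1j\prod_{t<j}Q(u_t,u_{t+1}).$$

**Observation 1.** The closed walks in a set $U$ have total mass
$$\sum_{j\ge1}\frac{\operatorname{tr}(Q_U^j)}j=-\ln\det(I-Q_U).$$
By Cramer's rule, those that contain a given $u\in U$ have total mass $\ln G_U(u,u)=-\ln(1-r_U(u))$.

So a return probability can only grow substantially if new closed walks of substantial mass appear. We will move many terminals into $W$ while creating little mass. A few new terminals then suffice to restore the bound on all return probabilities.

### 4.1 Fold

Let $\alpha=1/(4L)$, and use one pass to compute the out-degrees. For each vertex $u$, choose a multiple $w_u$ of $2^{-O(\log n)}$ such that
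$$1-2\alpha\le d(u)w_u\le1-\alpha .$$
The chain $Q_0$ gives probability $w_u$ to each edge leaving $u$. For a large constant $c_2$, set
$$\gamma=\frac1{\lceil c_2\ln n\rceil},\qquad\delta=\gamma^2,\qquad\eta=324\gamma^2,\qquad D=\left\lfloor\frac1{2\eta}\right\rfloor,\qquad J=\lceil\log_2n\rceil .$$

Fold runs $D=O(\log^2n)$ rounds. Round $i$ starts with a chain $Q_i$, terminals $S_i$ and non-terminals $W_i=V\setminus S_i$. It maintains the invariant
$$r_{W_i}(u)\le i\eta\quad\text{in $Q_i$, for all }u\in W_i. \tag{1}$$
In particular, $W_i$ is light.

**Algorithm 3: Fold**

Set $S_0=V$. For $i=0,\dots,D-1$, write $S=S_i$ and $W=W_i$, and run four phases.

1. *Cells.* For $u\in W$ and $f\in S$, let $h(u,f)$ be the probability that the $W$-excursion from $u$ ends in $f$. Estimate all $h(u,f)$ up to $\pm\delta/2$. Let $C_f$ consist of $f$ and all $u$ whose estimate is at least $\delta/2$.
2. *Shortcuts.* Compute $\delta$-tight shortcuts in $Q_i$, and abort if the verification fails. Let $Q_{i+1}=Q_i'$. The remaining phases refer to $Q_{i+1}$.
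3. *Release.* For $f,g\in S$, let $H(f,g)$ be the probability that the $W$-excursion from $f$ ends in $g$. Put each terminal into a set $F_0$ independently with probability $\gamma$. Estimate all $H(f,F_0)$ up to $\pm\gamma$. Let $F$ contain those $f\in F_0$ whose estimate is at most $4\gamma$.
4. *Promotion.* Set $U=A=W\cup F$. For $j=0,\dots,J$:
   - Estimate $r_U(u)$ up to $\pm\eta/4$ for all $u\in A$. Remove $u$ from $A$ if its estimate is at most $(i+3/4)\eta$.
   - *Promote* each remaining $u\in A$ independently with probability $p_j=2^{j-J}$, that is, remove it from both $A$ and $U$.

   Finally, set $W_{i+1}=U$.

Phase 3 resembles the choice of diagonally dominant subsets in Laplacian solvers [13]. The doubling probabilities in Phase 4 follow parallel and local algorithms for set cover [4, 9].

All estimates use Lemma 2. In Phase 1, the estimates for a fixed $u$ are frequencies of disjoint events and sum to at most $1$. Hence $u$ lies in at most $2/\delta$ cells, and the cells have total size at most $2n/\delta$.

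We first check that the new chains remain accessible, although they may be dense.

**Lemma 7.** Each $Q_i$ is a streamed chain with powers of two as denominators, and $Q_i(u,\dagger)\ge\alpha/2$ for all $u$.

*Proof.* Lemma 5 gives $Q_i(u,\dagger)\ge(1-\delta)^i\alpha\ge(1-D\delta)\alpha\ge\alpha/2$.

For each round, we store $x_f$, $z_f$ and $q_f$ on $C_f$. Column $b$ of $Q_{i+1}$ has three kinds of entries:

- $Q_i(u,b)$ in the rows $u\in W_i$,
- $\sum_ax_f(a)Q_i(a,b)$ in the rows $f\in S_i$ with $b\notin C_f$,
- the stored value $q_f(b)$ in the rows $f\in S_i$ with $b\in C_f$.

Thus it is the image of column $b$ of $Q_i$ under a known non-negative linear map, plus stored values.

To stream $Q_i$, we treat each input edge, each value $Q_0(u,\dagger)$ and each stored $q_f(b)$ as a column with one non-zero entry. We apply the maps of all subsequent rounds before $i$ to it, and report the at most $n$ resulting entries as items. This gives polynomially many items. All of them are multiples of $2^{-O(D\log n)}$, so the computation and the stored values take $\tilde O(n)$ bits. ∎

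The next two lemmas concern an *ideal* execution. In it, any batch of estimates that misses its accuracy is replaced by the exact values, and any failed solver call is replaced by a successful one. We assume (1) at the start of round $i$. Phase 2 does not alter the rows of $W$, so $h$ and $r_W$ are the same in $Q_i$ and $Q_{i+1}$.

**Lemma 8.** The set $F$ satisfies the following.

- (a) $\mathbb E|F|\ge\gamma|S|/2$.
- (b) The closed walks in $W\cup F$ that meet $F$ have total mass at most $27\gamma^2|F|$.
- (c) $G_{W\cup F}(u,u)\le6$ for all $u\in W\cup F$.

*Proof.* Every $u\in W\setminus C_f$ has $h(u,f)\le\delta$. Since the shortcuts are $\delta$-tight,
$$H(f,f)\le q_f(C_f)+\sum_{u\in W\setminus C_f}q_f(u)h(u,f)\le2\delta .$$

For (a), note that $H(f,F_0\setminus\{f\})$ has expectation at most $\gamma$ and is independent of the event $f\in F_0$. By Markov's inequality, it is at most $2\gamma$ with probability at least $1/2$. In that case $H(f,F_0)\le2\gamma+2\delta\le3\gamma$, and the estimate is at most $4\gamma$. Hence $\Pr[f\in F]\ge\gamma/2$.

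For (b), the matrix $H_F$ has row sums at most $5\gamma\le1/2$. The Schur complement of $I-Q_{i+1}$ on $W\cup F$, after eliminating $W$, is $I-H_F$. By Observation 1, the mass in question equals
$$-\ln\det(I-H_F)=\sum_{j\ge1}\frac{\operatorname{tr}(H_F^j)}j\le|F|\Big(2\delta+\sum_{j\ge2}\frac{(5\gamma)^j}2\Big)\le27\gamma^2|F| .$$

For (c), the bound on the row sums shows that a walk visits $F$ at most twice in expectation before leaving $W\cup F$. This settles $u\in F$. These visits cut the walk into at most three stretches inside $W$ in expectation. Since $W$ is light, each stretch visits a given $u\in W$ at most twice in expectation, regardless of the past. ∎

**Lemma 9.** After Phase 4, invariant (1) holds for $i+1$. Given the outcome of Phases 1 to 3, the expected number of promoted vertices is at most $|F|/2$.

*Proof.* Since $p_J=1$, every vertex $u$ that remains in $U$ was removed from $A$ because of its estimate. At that moment $r_U(u)\le(i+1)\eta$, and $r_U(u)$ cannot grow as $U$ shrinks. This proves the invariant.

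Let $A_j$ and $U_j$ be the sets $A$ and $U$ just before the promotions of iteration $j$. Let $\Omega$ be the set of closed walks in $W\cup F$ that meet $F$. We charge the promotions to $\Omega$.

Every $u\in A_j$ has $r_{U_j}(u)\ge(i+1/2)\eta$. The closed walks in $U_j$ that contain $u$ and avoid $F$ lie in $W$. By (1) and Observation 1, their mass is at most $-\ln(1-i\eta)$. Therefore
$$\sum_{\omega\in\Omega:\ u\in\omega\subseteq U_j}\nu(\omega)\ \ge\ -\ln\big(1-(i+\tfrac12)\eta\big)+\ln(1-i\eta)\ \ge\ \frac\eta2 . \tag{2}$$

Fix $\omega\in\Omega$, and view it as a set of vertices. Let $a_j(\omega)=p_j|\omega\cap A_j|$ if $\omega\subseteq U_j$, and $a_j(\omega)=0$ otherwise. We claim that $\mathbb E\sum_ja_j(\omega)\le3$.

We have $a_0\le1$, and $a_{j+1}\le2a_j$ because $A$ only shrinks. Say that $\omega$ is *destroyed* in the first iteration that promotes one of its vertices. Condition on the history before the promotions of iteration $j$. If $\omega\subseteq U_j$, it survives these promotions with probability at most $e^{-a_j}$. Hence, under this conditioning,
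$$\mathbb E[a_{j+1}]\le2a_je^{-a_j}\le2(1-e^{-a_j})\le2\Pr[\omega\text{ is destroyed in iteration }j].$$
The same bound is trivial if $\omega\not\subseteq U_j$. Since $\omega$ is destroyed at most once, summing over $j$ proves the claim.

By (2), the claim and Lemma 8(b), the expected number of promoted vertices is
$$\sum_j\mathbb E\big[p_j|A_j|\big]\le\frac2\eta\sum_{\omega\in\Omega}\nu(\omega)\,\mathbb E\sum_ja_j(\omega)\le\frac6\eta\cdot27\gamma^2|F|=\frac{|F|}2 .\qquad∎$$

**Theorem 10.** Whp, Fold does not abort, uses $O(\log^4n)$ passes and $\tilde O(n)$ bits, and produces chains such that each $W_i$ is light in $Q_i$ and $W_D=V$.

*Proof.* In the ideal execution, (1) holds initially because $W_0$ is empty, and Lemma 9 preserves it. By Lemmas 8(a) and 9,
$$\mathbb E|S_{i+1}|\le\mathbb E|S_i|-\tfrac12\mathbb E|F|\le(1-\gamma/4)\,\mathbb E|S_i| .$$
Since $\gamma D=\Omega(c_2\ln n)$, we get $\mathbb E|S_D|\le ne^{-\gamma D/4}\le n^{-c}$ for large $c_2$. So $S_D$ is empty whp.

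The conditions of Lemma 2 hold by (1) in Phases 1 and 3, and by Lemma 8(c) in Phase 4. Those of Lemma 5 hold by Lemma 7. A union bound shows that the real and the ideal execution coincide whp.

Each round uses $O(\log n)$ passes for estimates and $O(\log^2n)$ passes for shortcuts. All estimates have accuracy $1/\operatorname{polylog} n$, so the memory is $\tilde O(n)$. ∎

### 4.2 StreamWalk

The final algorithm samples walks in the light chain $Q_D$ and unfolds them level by level. A rejection step removes the bias caused by rounding the weights $w_u$.

**Algorithm 4: StreamWalk**

*Data:* a graph stream, a length $L$, and $k\le n^{O(1)}$ start vertices.

1. Run Fold.
2. Use LightWalk to sample $\Theta(\log n)$ independent $Q_D$-walks for each requested walk. We call them its *trials*.
3. For $i=D-1,\dots,0$, use one call of Unfold to turn all trials into $Q_i$-walks.
4. If a trial begins with $u_0,\dots,u_L\in V$, accept this prefix with probability $\prod_{t<L}\frac{1-2\alpha}{d(u_t)w_{u_t}}$.
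5. For each requested walk, output its first accepted prefix. If there is none, or if Fold aborted, simulate the walk afresh with one pass per step.

We first verify the output distribution and then bound the resources.

**Theorem 11.** StreamWalk outputs $k$ independent walks, each distributed exactly as in Definition 1.

*Proof.* Condition on the outcome of Fold, and assume that it did not abort. All shortcuts have then been verified. The statements on distributions in Lemmas 3 and 6 require neither lightness nor a successful solver. So after line 3, the trials are independent $Q_0$-walks.

Let $P$ be the transition matrix of the input graph, so that $Q_0(u,v)=d(u)w_uP(u,v)$. A trial yields the accepted prefix $u_0,\dots,u_L$ with probability
$$(1-2\alpha)^L\prod_{t<L}P(u_t,u_{t+1}).$$
The first factor does not depend on the prefix. Hence accepted prefixes have the correct distribution, as do the walks simulated afresh in line 5. ∎

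**Theorem 12.** Whp, StreamWalk uses $O(\log^4n)$ passes and $\tilde O(n+kL)$ bits.

*Proof.* Condition on an outcome of Fold as in Theorem 10. Then $Q_D$ is light, and by Lemma 6 so is the chain $R$ of every level. A trial is accepted with probability $(1-2\alpha)^L\ge1/2$, so whp no walk is simulated afresh.

Let $k'=O(k\log n)$ be the number of trials, and let $\Lambda_i$ be their total length as $Q_i$-walks. By Lemma 7, each step ends a walk with probability at least $\alpha/2$. For a suitable integer $t=O(L\log n)$, we obtain
$$\mathbb E\big[\max\{\Lambda_i-k't,0\}\big]\le k'\cdot\frac2\alpha\,(1-\alpha/2)^t\le n^{-c-1}.$$
By Markov's inequality, whp $\Lambda_i\le k't+1$. For the same reason, whp the conditional expectation of $\Lambda_i$, given everything sampled before the call of LightWalk on level $i$, is at most $k't+1$.

Each request and each step of an $R$-walk contributes a step to the unfolded walks. So on every level, both the number of requests and the quantity $\Lambda$ in Lemma 3 are $\tilde O(kL)$ whp. Each of the $D+1$ levels therefore takes $O(\log^2n)$ passes and $\tilde O(n+kL)$ bits. ∎

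Stopping the algorithm when it exceeds these bounds makes them hold in the worst case, at the price of total variation error $n^{-c}$. With $M\ge n\log^{c_0}n$ bits, for a large constant $c_0$, we can generate a longer walk in consecutive pieces of length $M/\operatorname{polylog} n$ and write out each piece. This takes $\tilde O(1+L/M)$ passes.

## 5 Linear Systems

In this section, we prove Lemma 1. The sparsifier follows the sample-and-patch construction of [7] (see also [1]), and the sequence of rescalings follows [6]. We give full proofs because we must sparsify arbitrary parts of a stream, which need not be Eulerian.

### 5.1 Sparsification

For a non-negative $N\times N$ matrix $B$, let $\mathcal E_B(x)=\sum_{u,v}B(u,v)(x_u-x_v)^2$. A non-negative matrix $\tilde B$ is an *$\varepsilon$-approximation* of $B$ if it has the same row and column sums, and
$$|x(B-\tilde B)y^\top|\le\varepsilon\sqrt{\mathcal E_B(x)\mathcal E_B(y)}\qquad\text{for all }x,y .$$
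By Cauchy–Schwarz, a sum of $\varepsilon$-approximations is an $\varepsilon$-approximation of the sum. Moreover,
$$\mathcal E_{\tilde B}(x)=\mathcal E_B(x)+2x(B-\tilde B)x^\top\le(1+2\varepsilon)\mathcal E_B(x).$$
Consequently, successive approximations with errors $\varepsilon$ and $\varepsilon'$ have combined error at most $\varepsilon''$, where $1+2\varepsilon''=(1+2\varepsilon)(1+2\varepsilon')$.

We use two standard inequalities.

- *Cheeger's inequality* [19]. In a weighted undirected graph of conductance at least $\phi$, every function $g$ on the vertices satisfies $\min_t\sum_v\deg(v)(g_v-t)^2\le2\phi^{-2}\sum_{\{u,v\}}w_{uv}(g_u-g_v)^2$.
- *Matrix Bernstein* [20, Theorem 1.6]. Let $Z_j$ be independent mean-zero matrices with at most $N$ rows and $N$ columns. Suppose that all $\|Z_j\|$, $\|\sum_j\mathbb EZ_jZ_j^\top\|$ and $\|\sum_j\mathbb EZ_j^\top Z_j\|$ are at most $1/K$. Then $\Pr[\|\sum_jZ_j\|\ge\theta]\le2Ne^{-3K\theta^2/8}$ for $0<\theta\le1$.

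**Lemma 13.** Let $B$ be a non-negative matrix of dimension $N=\tilde O(n)$, given as a stream of polynomially many items whose weights are polynomially bounded multiples of $2^{-O(\log n)}$. One pass and $\tilde O(n)$ bits suffice to compute whp a $\frac1{32}$-approximation of $B$.

*Proof.* We first compute an $\varepsilon$-approximation of a matrix held in memory. Assume that its entries are multiples of $2^{-b}$ with sum at most $2^b$, where $b$ and $1/\varepsilon$ are polylogarithmic.

View the matrix as a weighted bipartite graph between rows and columns, and let $\phi=1/(8b+4)$. As long as some piece has a cut of conductance below $\phi$, split it. Charge the cut edges to the side of smaller volume, in proportion to the degrees. The volume of a vertex's piece halves whenever the vertex is charged, so this happens at most $2b+1$ times. Hence at most half of the total weight is cut.

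Repeating the procedure on the cut edges exhausts the matrix after $2b+1$ repetitions. The matrix is thus a sum of pieces of conductance at least $\phi$, and each row and column occurs in at most $2b+1$ pieces.

Consider a piece $X$ with positive row sums $\rho_u$ and column sums $\sigma_v$. Write $\|Y\|_*$ for the spectral norm of the matrix with entries $Y(u,v)/\sqrt{\rho_u\sigma_v}$. Applying Cheeger's inequality with the values of $x$ on both sides gives a number $t$ with
$$\sum_u\rho_u(x_u-t)^2+\sum_v\sigma_v(x_v-t)^2\le2\phi^{-2}\mathcal E_X(x).$$
If $\tilde X$ has the same row and column sums as $X$, then shifting $x$ or $y$ by a constant does not change $x(X-\tilde X)y^\top$. It therefore suffices to find such a matrix $\tilde X\ge0$ with $\|X-\tilde X\|_*\le6\theta$, where $\theta=\varepsilon\phi^2/12$.

Let $K=\Theta(\theta^{-2}\log n)$. Keep each entry independently with probability
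$$\min\{1,\ KX(u,v)(1/\rho_u+1/\sigma_v)\},$$
and divide it by this probability. Call the result $X_1$. After normalization by $\sqrt{\rho_u\sigma_v}$, the error of an entry has absolute value at most $1/K$ and variance at most $X(u,v)/(K(\rho_u+\sigma_v))$. These variances sum to at most $1/K$ in each row and column. So $\|X-X_1\|_*\le\theta$ whp. By Chernoff bounds, whp all row and column sums change by a factor within $1\pm\theta$, and the number of kept entries is $O(K)$ times the number of rows and columns.

Let $X_2$ be $X_1/(1+\theta)$, rounded down to multiples of the largest power of two below $\theta2^{-b}/N$. The row and column sums of $X_2$ lie between $1-3\theta$ and $1$ times those of $X$. Greedily matching row deficits with column deficits gives a matrix $X_3\ge0$ such that $\tilde X=X_2+X_3$ has the required sums. Each entry of $X_3$ clears a deficit, so $X_3$ has at most as many entries as there are rows and columns.

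By Cauchy–Schwarz, a non-negative matrix with row sums at most $s\rho_u$ and column sums at most $s\sigma_v$ has $\|\cdot\|_*\le s$. Hence $\|X_1-X_2\|_*\le2\theta$ and $\|X_3\|_*\le3\theta$, which gives $\|X-\tilde X\|_*\le6\theta$. Summing over the pieces yields an $\varepsilon$-approximation with $\tilde O(n)$ entries, all multiples of $2^{-b-O(\log n)}$.

We process the stream by the usual merge-and-reduce scheme. Each item is a matrix of level $0$. Whenever two matrices have the same level, we replace them by an $\varepsilon$-approximation of their sum, placed on the next level. There are $\lambda=O(\log n)$ levels, so $b=O(\log^2n)$ throughout. For $\varepsilon=1/(100\lambda)$, the sum of the remaining matrices has error at most $((1+2\varepsilon)^\lambda-1)/2\le1/32$. ∎

### 5.2 Solver

*Proof of Lemma 1.* Let $N$ be the number of states, let $T$ bound the expected length of a walk, and assume $\zeta\le1$. For $\kappa>0$, write $M_\kappa=(1+\kappa)I-Q$. The inverse of $M_\kappa$ is non-negative with row sums at most $\min\{T,1/\kappa\}$. So every $y$ with $\|yM_\kappa-\beta\|_\infty\le1$ has polynomially bounded norm $\|y\|_1\le TN(\|\beta\|_\infty+1)$.

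We may therefore round the items of $Q$ down to multiples of $2^{-O(\log n)}$, and replace $I-Q$ by $M_\kappa$ for a small enough $\kappa=n^{-O(1)}$. Each change affects the residual by at most $\zeta/3$. It remains to solve a system in this $M_\kappa$.

Call $\pi$ a *$\kappa$-scaling* if all entries of $\pi M_\kappa$ lie in $[1/2,3/2]$. Its entries then lie between $1/(2+2\kappa)$ and $3N/(2\kappa)$. For the least power of two $\kappa\ge2N$, the vector $\mathbf 1/\kappa$ is a $\kappa$-scaling.

We claim that a $\kappa$-scaling lets us solve systems in $M_{\kappa'}$, where $\kappa'=15\kappa/16$, to any inverse polynomial accuracy in $O(\log n)$ passes. Solving with right-hand side $\mathbf 1$ gives a $\kappa'$-scaling. After $O(\log n)$ such stages $\kappa$ is small enough, and a last stage solves the system for $\beta$. So the claim implies the lemma.

To prove the claim, let $\Pi=\operatorname{diag}(\pi)$, $B=\Pi Q$ and $A=\Pi M_\kappa$. The row sums $\rho_u$ of $A$ are at least $\kappa\pi_u$, and its column sums $\sigma_u$ are positive. Thus
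$$\|x\|_A^2:=xAx^\top=\frac12\mathcal E_B(x)+\sum_u\frac{\rho_u+\sigma_u}2x_u^2$$
defines a norm that is within polynomial factors of the Euclidean norm. It satisfies $\mathcal E_B(x)\le2\|x\|_A^2$ and $\kappa\,x\Pi x^\top\le2\|x\|_A^2$.

Compute $\tilde B$ by Lemma 13, and let $\tilde A=(1+\kappa)\Pi-\tilde B$ and $A'=\Pi M_{\kappa'}$. Since $\tilde A-A'=(B-\tilde B)+\frac\kappa{16}\Pi$, we obtain
$$|x(\tilde A-A')w^\top|\le\tfrac3{16}\|x\|_A\|w\|_A,\qquad x\tilde Ax^\top\ge\tfrac{15}{16}\|x\|_A^2 .$$

For a right-hand side $\beta'$, we solve $xA'=\beta'$ and return $x\Pi$. Starting from $x=0$, iterate
$$x\leftarrow x+(\beta'-xA')\tilde A^{-1}.$$
Successive errors $e,e'$ satisfy $e'\tilde A=e(\tilde A-A')$. Multiplying by $e'^\top$ shows that $\|e'\|_A\le\|e\|_A/5$. Hence $O(\log n)$ iterations suffice, and each needs one pass to compute $xA'$.

The inverse of $\tilde A$ is applied in memory. Indeed, $\Pi^{-1}\tilde B$ has row sums at most $1$, so polynomially many terms of the Neumann series give any inverse polynomial accuracy. Since the iteration contracts, such errors accumulate only by a constant factor. The same holds for rounding all iterates to $O(\log n)$ bits. ∎

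## 6 Lower Bounds

An algorithm that stores its walk needs $\Omega(L)$ bits. We now show that the dependence on $L$ remains even if the walk is written, in order, to a write-only tape.

**Theorem 14.** Let $L\le n^2$. An algorithm that writes out a walk of length $L$ with total variation error at most $1/2$, using $p$ passes and $M$ bits, satisfies $pM=\Omega(L)$.

*Proof.* Let $\ell=\lfloor n/4\rfloor$. By truncating the output, we may assume $L\le\ell^2/25$. We may also assume $p\le L/16$.

The graph has two sides, each consisting of $\ell$ pairs of vertices. Leftover vertices receive a loop. For every vertex $u$ and every pair on the opposite side, an independent fair bit decides which vertex of the pair receives an edge from $u$. Alice holds the edges leaving the first side, and Bob those leaving the second side.

Each step of a walk selects a uniformly random pair and reveals one bit. Two given steps reveal the same bit with probability at most $1/\ell^2$, since the later step and its predecessor must both select prescribed pairs. The expected number of steps that repeat a bit is thus at most $L^2/(2\ell^2)\le L/50$. By Markov's inequality, the output is a valid walk with at most $L/8$ repetitions with probability at least $1-8/50-1/2>1/3$.

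The players simulate the algorithm with shared randomness, exchanging at most $2pM$ bits. The output consists of at most $2p$ blocks, each written by one player. In a block of $t$ vertices, at least $(t-2)/2$ steps reveal a bit of the other player. In the event above, the players therefore name at least $L/2-2p-L/8\ge L/4$ distinct bits of each other. So one player names at least $L/8$ of them, all correctly.

A player's output is determined by that player's input, the randomness and the transcript. For a fixed transcript, it names $L/8$ distinct bits of the other player without error with probability at most $2^{-L/8}$. A union bound gives $1/3\le2\cdot2^{2pM-L/8}$, and the claim follows. ∎

Panigrahy [17] also asked about approximating the distribution after $L$ steps. Theorem 12 with $k=O(\varepsilon^{-2}\log n)$ estimates all its entries up to $\pm\varepsilon$ in $\tilde O(n+L/\varepsilon^2)$ space. High accuracy is much harder than exact sampling. The reduction is similar to the one for counting triangles [3].

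**Proposition 15.** Estimating a given $L$-step transition probability up to $\pm n^{-3}$ with probability $2/3$ requires $pM=\Omega(n^2)$, even for $L\le n$.

*Proof.* Alice and Bob hold sets $X,Y\subseteq[\ell]^2$. Deciding whether they intersect with probability $2/3$ requires $\Omega(\ell^2)$ bits of communication [11].

We use $n=4\ell+1$ vertices: $s_i,a_i,b_i,t_i$ for $i\in[\ell]$, and a vertex $z=s_{\ell+1}=t_{\ell+1}$ with a loop. Each $s_i$ has one edge to $a_i$ and $\ell$ parallel edges to $s_{i+1}$. Each $t_i$ has one edge to $t_{i+1}$. For every pair $(i,j)$, Alice adds $a_i\to b_j$ if $(i,j)\in X$, and $a_i\to z$ otherwise. Bob adds $b_j\to t_i$ if $(i,j)\in Y$, and $b_j\to z$ otherwise.

A walk from $s_1$ that passes $a_i\to b_j\to t_{i'}$ reaches $t_\ell$ at time $\ell+2+i-i'$. For $L=\ell+2$, the probability of being at $t_\ell$ is therefore $0$ if the sets are disjoint. Otherwise, it is at least $1/(e(\ell+1)\ell^2)>2n^{-3}$. ∎

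## 7 Conclusions

We give an exact sampler for random walks in directed graph streams that whp uses $O(\log^4n)$ passes and $\tilde O(n+L)$ space. Together with Theorem 14, this determines the pass complexity of writing out a walk up to polylogarithmic factors, for $L\le n^2$ and at least $n\log^{c_0}n$ bits of memory.

We have not optimized the logarithmic factors, and those in the memory bound are large. It remains open whether the lower bound $\tilde\Omega(nL^{1/p})$ of [5] can be matched for constant $p\ge3$. It also remains open whether polylogarithmically many passes and $\tilde O(n)$ space suffice when $L$ is much larger than $n$ and only the last vertex of the walk is required.
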